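\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\sd}{\mathsf s}
\newcommand{\vt}{\vartheta}

\title{Elliptic cluster algebras, monodromy manifolds of $q$-difference systems, and elliptic isomonodromic flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct an elliptic version of cluster algebras. Tori are replaced by spaces of theta functions, and mutations are birational symplectic maps generated by elliptic dilogarithms. We prove the Laurent phenomenon for every seed with very general parameters. We then show that the coordinate ring of the monodromy manifold of a very general Fuchsian $q$-difference system, of any rank and degree, is an elliptic cluster algebra, and that reorderings of its exponents are compositions of mutations. Finally, we prove that Krichever's elliptic isomonodromic flows of any rank, as well as Sakai's elliptic Painlev\'e equation, are compositions of elliptic mutations. This gives a precise form and a proof, in general position, of two conjectures of Gavrylenko.
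\end{abstract}

\tableofcontents

\section{Introduction}

Cluster mutations \cite{FZ} are birational maps between algebraic tori, whose non-monomial part is generated by the Euler dilogarithm \cite{FG}. Their main property is the Laurent phenomenon. Geometrically, it says that a mutation is an isomorphism in codimension one between two varieties glued from tori \cite{BFZ,GHK}. This structure appears twice in the theory of isomonodromic deformations. It gives coordinates on monodromy manifolds of differential equations, and it describes $q$-Painlev\'e flows as sequences of mutations \cite{BGM}.

One level higher, both objects involve an elliptic curve. The monodromy data of a $q$-difference system form a matrix of theta functions. The resulting manifolds have been studied in detail for $q$-Painlev\'e VI \cite{ORS,RS,JR,JMR}. The isomonodromic flows of this level are those of elliptic difference equations \cite{Kri,Sak}.

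In \cite{Gav}, Gavrylenko solved the connection problem for $q$-Painlev\'e III$_3$ and found that the transformation of the monodromy data is generated by four elliptic dilogarithms. He proposed that this is the first instance of a general theory. Conjecture 8.3 of \cite{Gav} asks for elliptic mutations and elliptic cluster algebras that describe monodromy manifolds of $q$-difference systems and their automorphisms. Conjecture 8.4 states that elliptic isomonodromic flows are compositions of such mutations. Finding the definitions is a part of the problem.

\medskip

Here we build such a theory. A seed consists of finitely many nodes and walls. A node carries a theta function $Q$ and an invertible function $R$ on its zeros. A wall is a linear relation between the zeros, with arbitrary integer coefficients. There are three mutations. The \emph{shear} multiplies $R$ by theta functions. The \emph{swap} exchanges $Q$ and $R$. The \emph{join} merges two nodes into one by the exchange relation
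\[
\vt_c\,Q=AB-A'B',
\]
and so changes the shape of the seed. The transformation of \cite{Gav} is the simplest swap. We prove the following results.
\begin{enumerate}
\item Mutations are symplectic and are generated by elliptic dilogarithms (Theorem \ref{thm:gen}). They satisfy the Laurent phenomenon (Theorem \ref{thm:laurent}).
\item For all $n,d\ge2$, the coordinate ring of the monodromy manifold of Fuchsian systems of rank $n$ and degree $d$ is an elliptic cluster algebra. Reorderings of the exponents act by mutations (Theorem \ref{thm:mon}).
\item For the elliptic cluster surfaces of del Pezzo and Sakai type, \emph{every} symplectic isomorphism is a composition of mutations (Theorem \ref{thm:surf}).
\item Elliptic isomonodromic flows of any rank, with any number $d\geq 2$ of rank one poles, are compositions of mutations (Theorem \ref{thm:flows}).
\end{enumerate}
The Laurent phenomenon and its consequences are proved for very general parameters. In dimension greater than two we do not classify all abstract automorphisms.

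Several ingredients have predecessors. Our charts are the reduced transversal Hilbert schemes that occur in elliptic Coulomb branches \cite{FMP}. Gluing them along shears follows Teleman's description of Coulomb branches \cite{Tel}, and our form of the Laurent phenomenon is modelled on \cite{BFZ,GHK}. The generating function of the swap is known from the discrete Ruijsenaars system \cite{NRK}. It is the classical limit of the kernel of the elliptic Fourier transform \cite{SW}, which serves as a duality wall in \cite{GK}. The combinatorial pattern of the join, adding an edge to a Dynkin diagram, appears among the dualities of five-dimensional gauge theories proposed by Bhardwaj \cite{Bha} on the basis of Calabi-Yau geometry. Pad\'e interpolation was applied to elliptic Painlev\'e equations in \cite{NTY}. Coordinates given by minors go back to \cite{GKLO}, and Poisson structures on matrices of theta functions were studied in \cite{HP}. Generating functions for refactorization of rational matrices appear in \cite{Dzh}, and spaces of initial conditions for elliptic difference equations were constructed by different means in \cite{Rai}.

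\subsubsection*{Structure of the paper}
Section \ref{sec:seeds} defines seeds and mutations and computes their generating functions. Section \ref{sec:laurent} proves the Laurent phenomenon. Section \ref{sec:chains} contains an exchange lemma for chains of line bundles. We apply it to monodromy manifolds in Section \ref{sec:mon} and, after a Fourier-Mukai transform, to elliptic flows in Section \ref{sec:flows}. Section \ref{sec:surf} treats surfaces, including the example of \cite{Gav}. Section \ref{sec:disc} lists what remains open. Each section opens with its main statements, and the subsections contain the proofs.

\section{Seeds and mutations}\label{sec:seeds}

In this section we define the charts, the algebra \eqref{eq:algebra} of a seed, and the three mutations \eqref{eq:shear}, \eqref{eq:swap}, \eqref{eq:join}. Their generating functions are listed in Theorem \ref{thm:gen}.

Fix $0<|q|<1$ and put $E=\C/(2\pi i\Z+\Z\log q)$. We use the odd theta function and the elliptic dilogarithm
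\[
\vt(\xi)=e^{-\xi/2}(e^\xi;q)_\infty(qe^{-\xi};q)_\infty,\qquad \partial_\xi\gamma(\xi)=\log\vt(\xi).
\]
Our $\gamma$ differs from that of \cite{Gav} by $-\xi^2/4$. We write $\vt_c(\xi)=\vt(\xi-c)$ and
\[
G(x|y)=\sum_{a,b}\gamma(x_a-y_b).
\]
For a line bundle $L$ on $E$, the point $[L]\in E$ is the sum of its divisor, and $|L|$ is the projective space of its sections. Tensor products of line bundles are written as products.

\subsection{Charts}

A \emph{node} is a pair of line bundles $(\Lambda,M)$ with $N=\deg\Lambda\ge2$. We call $N$ its degree and $M$ its twist. Let $T(\Lambda,M)$ be the variety of pairs $(Q,R)$, where $Q\in|\Lambda|$ and $R$ is a nowhere vanishing section of $M$ on the scheme $D_Q=\{Q=0\}$, taken up to a constant factor. If the zeros $x_a$ of $Q$ are simple, put $r_a=R(x_a)$ and
\begin{equation}
\omega=\sum_a d\log r_a\wedge dx_a .
\end{equation}
This form does not depend on local trivializations of $M$. It does not depend on the scale of $R$ either, since $\sum x_a=[\Lambda]$ is fixed. A \emph{chart} is a finite product $T=\prod_{i\in I}T(\Lambda_i,M_i)$ with the sum of these forms. Its dimension is $2g$, where $g=\sum(N_i-1)$.

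\begin{lemma}\label{lem:chart}
A chart is a smooth rational symplectic variety. Its invertible functions are constant, and its divisor class group has rank $|I|$.
\end{lemma}

Indeed, $T(\Lambda,M)$ is the complement of a hypersurface in a $\PP^{N-1}$-bundle over $|\Lambda|$. The hypersurface is irreducible, being the image of $\{(\xi,Q,R):Q(\xi)=R(\xi)=0\}$, which is a tower of projective bundles over $E$. So $T$ is obtained from a rational projective variety of Picard rank $2|I|$ by removing $|I|$ prime divisors with independent classes. This gives the statements on units and divisors.

If we extend $R$ to a neighbourhood of $D_Q$, then
\[
\omega=-\frac1{2\pi i}\oint \delta\log R\wedge\delta\log Q\;d\xi ,
\]
where $\delta$ is the differential at fixed $\xi$ and the contour encloses $D_Q$. Hence $\omega$ is regular also at multiple zeros. The fibres over $|\Lambda|$ are isotropic. The form pairs $\delta R/R\in H^0(\OO_{D_Q})/\C$ with $\delta Q/Q\in H^0(\OO(D_Q))/\C$ by the sum of residues, and this pairing is perfect by Serre duality. This proves the lemma.

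\subsection{Walls}

Let $\mathbf A$ be the variety of ordered zeros $x=(x_{ia})$, with $\sum_ax_{ia}=[\Lambda_i]$. Put $W=\prod S_{N_i}$ and $\mathbf B=\mathbf A/W=\prod|\Lambda_i|$.

A \emph{wall} is a pair $h=(v,m)$ with $v\in\bigoplus\Z^{N_i}$ and $m\in E$. It is taken modulo $W$ and modulo $(v,m)\sim(v+\mathbf 1_i,m+[\Lambda_i])$, where $\mathbf 1_i=(1,\dots,1)\in\Z^{N_i}$. We sort the entries of $v$ at each node in decreasing order and call the $g$ differences $v_{ia}-v_{i,a+1}$ the \emph{labels}. We require the labels to be coprime. Then $\{\langle v,x\rangle=m\}$ is a prime divisor in $\mathbf A$. Denote its image in $\mathbf B$ by $\mathbf B_h$. For general $m$, the divisors $\{\langle u,x\rangle=m\}$, $u\in Wv$, are distinct and are not diagonals. We always assume this.

The divisor $\sum_{u\in Wv}u_{ia}\{\langle u,x\rangle=m\}$ is invariant under the stabilizer of the index $(i,a)$. It therefore descends to the variety $\{(\xi,Q)\in E\times\mathbf B:Q_i(\xi)=0\}$. This variety is a $\PP^{N_i-2}$-bundle over $E$ times projective spaces, so every line bundle on it is a product of pullbacks from $E$ and from $\mathbf B$. Thus our divisor is the divisor of a rational section $F_i$ of such a product. Let $L_i$ be the factor coming from $E$. The \emph{shear} is the map
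\begin{equation}\label{eq:shear}
T\dashrightarrow T_h=\prod_iT(\Lambda_i,M_iL_i^{-1}),\qquad R_i\mapsto R_i/F_i .
\end{equation}
It is an isomorphism over $\mathbf B\setminus\mathbf B_h$. Comparing divisors, we get
\begin{equation}\label{eq:F}
F_i(x_{ia})=\prod_{u\in Wv}\vt(\langle u,x\rangle-m)^{u_{ia}},
\end{equation}
up to a factor independent of $a$ and the exponential of a polynomial.

Two examples will be used often. For the \emph{fundamental} wall $x_{i1}=m$ we have $F_i=\vt_m$. For the \emph{bifundamental} wall $x_{i1}-x_{j1}=0$ we have $F_i=Q_j$ and $F_j=1/Q_i$.

The shear is symplectic. Indeed, it changes $\omega$ by the $W$-invariant form $\sum d\log F_i(x_{ia})\wedge dx_{ia}$ on $\mathbf A$. Its polar part along $s=\langle u,x\rangle-m=0$ is $d\log s\wedge ds=0$. So this form is holomorphic, hence constant. The reflection representation of $W$ has no invariant alternating form, so it vanishes.

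Let $\nu_h$ be the valuation of $\C(T)$ given by the preimage of $\mathbf B_h$ in $T_h$. Along this divisor, $\langle v,x\rangle-m$ has order one and $r_{ia}/r_{ib}$ has order $v_{ia}-v_{ib}$.

\begin{definition}
A seed $\sd$ is a chart $T$ with a finite set $H$ of walls such that the divisors $\mathbf B_h$ are distinct. Its \emph{elliptic cluster algebra} is
\begin{equation}\label{eq:algebra}
\cA(\sd)=\OO(T)\cap\bigcap_{h\in H}\OO(T_h)\subset\C(T).
\end{equation}
Its variety $X(\sd)$ is obtained by gluing to $T$, for each $h$, the part of $T_h$ lying away from the other walls.
\end{definition}

We need $X(\sd)$ only up to codimension two. Its prime divisors are those of $T$ together with the $\nu_h$, and $\cA(\sd)=\OO(X(\sd))$. By Lemma \ref{lem:chart}, its class group has rank $|I|+|H|$.

\subsection{Mutations}

The following operations, with the induced action on walls, are \emph{isomorphisms} of seeds: relabelling of nodes or walls; translation of $\xi$ at one node; the reflection $(Q(\xi),R(\xi))\mapsto(Q(-\xi),1/R(-\xi))$ at one node; and, at a node of degree two, the replacement of $M$ by $M\Lambda$. The last one multiplies $R$ by any section of $\Lambda$ not proportional to $Q$. All of them preserve $\omega$. A composition of mutations may include isomorphisms.

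\subsubsection*{Shear}
The shear at $h=(v,m)\in H$ replaces $T$ by $T_h$ and $h$ by $h^*=(-v,-m)$. The other walls do not change. The shear at $h^*$ is its inverse.

\subsubsection*{Swap}
Suppose that a node has $\deg M=eN$ with $e=\pm1$, and that $M^e\not\cong\Lambda$. Since $M^e\Lambda^{-1}$ has no cohomology, $R^e$ extends uniquely to a section $Q'$ of $M^e$. The swap is the isomorphism
\begin{equation}\label{eq:swap}
T(\Lambda,M)\to T(M^e,\Lambda^e),\qquad (Q,R)\mapsto(Q',Q^e).
\end{equation}
Each wall is normalized so that the smallest entry of $ev$ at this node is zero, and then $(v,m)$ is left unchanged.

\subsubsection*{Join and cut}
Take $c\in E$, line bundles $\alpha,\alpha'$ of degree $a\ge2$, and line bundles $\beta,\beta'$ of degree $b\ge2$, such that
\[
\kappa:=[\alpha']-[\alpha]=[\beta]-[\beta']\neq0 .
\]
The \emph{split} seed has two nodes $(\alpha,\alpha'(-c))$ and $(\beta,\beta'^{-1}(c))$, with points $(A,R_\alpha)$ and $(B,R_\beta)$, and the wall
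\[
h_0=\big((0,\dots,0,-1)\oplus(1,0,\dots,0),\ \kappa\big).
\]
The \emph{merged} seed has one node $(\Lambda,M)=(\alpha\beta(-c),\alpha\beta'^{-1})$ of degree $N=a+b-1$, and two walls
\[
h_+=\big((1^a,0^{b-1}),\ [\alpha']\big),\qquad h_-=\big((0^{a-1},(-1)^b),\ -[\beta']\big),
\]
where exponents denote repetitions. Both seeds may have further nodes and walls.

Let $A'$ be the section of $\alpha'$ extending $\vt_cR_\alpha$, and $B'$ the section of $\beta'$ extending $\vt_c/R_\beta$. Scale them so that $AB-A'B'$ vanishes at $c$. The \emph{join} is
\begin{equation}\label{eq:join}
\vt_c\,Q=AB-A'B',\qquad R=\frac A{B'}=\frac{A'}B\quad\text{on }D_Q .
\end{equation}
Its inverse is the \emph{cut}. Any further wall is normalized at the merged node so that $v_1\ge\dots\ge v_a=0\ge\dots\ge v_N$. It corresponds to the wall with components $(v_1,\dots,v_a)$ and $(v_a,\dots,v_N)$ at the split nodes and with the same $m$. So the cut deletes one edge of the Dynkin diagram of $W$, replaces the two fundamental weights at its ends by their sum, and preserves all other labels.

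These mutations impose conditions only on degrees and labels. For the cut, the data $(\Lambda,M,h_\pm)$ determine $\alpha',\beta',\alpha,\beta,c$ in turn. For the join, the split seed determines $\alpha,\beta,\alpha',c,\beta'$ in turn, and we need $[\beta]-[\beta']-\kappa=0$. Translating the second node by $s$ changes this expression by $-s$, so exactly one translation achieves this.

The \emph{parameters} of a seed are the points $[\Lambda_i],[M_i],m\in E$, modulo translations of the nodes. Every mutation acts on them by an invertible algebraic map. We call a seed \emph{very general} if its parameters avoid a countable union of proper subvarieties. Each step below excludes only finitely many such subvarieties. There are countably many sequences of mutations, so a very general seed satisfies these conditions along all of them.

\subsection{Generating functions}

We say that $S$ generates a map if locally $\sum\log r\,dx-\sum\log r'\,dx'=dS$, for suitable branches of the logarithms.

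At each node put $\varphi_a=x_1+\dots+x_a$ and $t_a=r_a/r_{a+1}$ for $a<N$. Enumerate all these pairs by $k=1,\dots,g$. Then
\begin{equation}\label{eq:corner}
\omega=\sum_kd\log t_k\wedge d\varphi_k .
\end{equation}
Over the set of distinct zeros we now allow the $t_k$ to vanish, and call the locus $t=0$ the \emph{corner}.

\begin{definition}
A birational symplectic map $T\dashrightarrow T'$ is \emph{regular at the corner} if the following holds outside finitely many divisors $\{\langle u,x\rangle=\mathrm{const}\}$ of the corner. The map is induced by a local biholomorphism $(\varphi,t)\mapsto(\varphi',t')$ such that $t'_k/t_k$ are units and $\varphi'-\varphi$ is constant at $t=0$.
\end{definition}

This property is preserved by compositions and inverses.

\begin{theorem}\label{thm:gen}
Every mutation is a birational symplectic map, regular at the corner. The shear is generated by $\sum_{u\in Wv}\gamma(\langle u,x\rangle-m)$, up to a polynomial. The swap is generated by $e\,G(x|y)$, where $y$ are the zeros of $Q'$. The cut is generated by the stationary value in $w$ of
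\begin{equation}\label{eq:cutgen}
G(x|y)-G(x|w)+G(y|w)+G(\zeta|w)-G(c|w)-G(\zeta|c),
\end{equation}
where $x,y,\zeta,w$ are the zeros of $Q,A,B,B'$, and $\sum w_j=[\beta']$ is fixed.
\end{theorem}

For the shear this follows from \eqref{eq:F}. For the other mutations we use the Pad\'e interpolation problem $R=A/B'$.

\begin{lemma}\label{lem:pade}
Let $\Lambda,\alpha,\beta'$ have degrees $N=a+b-1$, $a$, $b$. The two maps
\[
(Q,A,B')\mapsto(Q,A/B'),\qquad (Q,A,B')\mapsto\big((A,Q),(B',1/Q)\big)
\]
from $|\Lambda|\times|\alpha|\times|\beta'|$ to charts are birational. The induced map between the charts is generated by $G(x|y)-G(x|w)$ and is regular at the corner.
\end{lemma}

To prove this, put $\delta_j=x_j-y_j$ for $j<a$ and $\delta_j=x_j-w_{j-a+1}$ for $j>a$. The points $y_a$ and $w_1$ are determined by the classes, so $(x,\delta)$ are local coordinates on the space of triples. At $\delta=0$ there are no further coincidences among $x,y,w$, provided that $x$ avoids finitely many divisors $\{\langle u,x\rangle=\mathrm{const}\}$. Hence each of the ratios
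\[
\frac{r_j}{r_a},\ \ \frac{Q(y_j)}{Q(y_a)}\quad(j<a),\qquad\qquad \frac{r_a}{r_j},\ \ \frac{Q(w_{j-a+1})}{Q(w_1)}\quad(j>a)
\]
is $\delta_j$ times a unit. On either side, the zeros and these ratios are therefore local coordinates, and corresponding ratios differ by units. The ratios are the products $t_j\cdots t_{a-1}$ and $t_a\cdots t_{j-1}$, and the same products of the $t'_k$. So $t'_k/t_k$ are units. At the corner,
\begin{equation}\label{eq:match}
y_j=x_j\quad(j<a),\qquad w_j=x_{a-1+j}\quad(j>1).
\end{equation}

In particular, both maps are generically finite and dominant. Their fibres are irreducible, because they are given by linear conditions: on $(A,B')$ for the first map, and on $Q$ for the second. So both maps are birational. Up to constants, the derivatives of $G(x|y)-G(x|w)$ in $x_j,y_j,w_j$ are $\log(A/B')(x_j)$, $-\log Q(y_j)$ and $\log Q(w_j)$. This gives the generating function and proves the lemma.

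The same computation with $B'$ omitted and $a=N$ treats the swap with $e=1$. With $A$ omitted and $a=1$ it treats $e=-1$.

It remains to factorize the join. By \eqref{eq:join}, up to constants, $A'/\vt_c=Q/B'$ on $D_A$ and $1/B=A/(\vt_cQ)$ on $D_{B'}$. So the join is the composition
\begin{multline*}
\big((A,A'/\vt_c),(B,\vt_c/B')\big)\mapsto\big((A,A'/\vt_c),(B,1/B')\big)\mapsto\big((A,A'/\vt_c),(B',1/B)\big)\\
\mapsto\big((A,Q),(B',1/Q)\big)\mapsto(Q,A/B').
\end{multline*}
The first arrow is a fundamental shear, and the second is a swap. The third consists of a bifundamental and a fundamental shear. The last is the inverse of the map of Lemma \ref{lem:pade}. Adding the generating functions of the inverse steps gives \eqref{eq:cutgen}. This completes the proof of Theorem \ref{thm:gen}.

By \eqref{eq:match}, our rules for transforming walls mean that the labels are preserved and that the divisor $\{\langle v,x\rangle=m\}$ is transported along the corner.

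\begin{remark}
At $q=0$ we have $\gamma(\xi)=-\mathrm{Li}_2(e^\xi)-\xi^2/4$. Formula \eqref{eq:F} then becomes, up to monomials, a product of commuting ordinary cluster transformations.
\end{remark}

\section{Laurent phenomenon}\label{sec:laurent}

Regular functions on a chart play the role of Laurent polynomials. In this section we prove the following

\begin{theorem}\label{thm:laurent}
Let $\sd$ be a very general seed, and let $\sd'$ be obtained from it by any sequence of mutations. Then the map $X(\sd)\dashrightarrow X(\sd')$ is a symplectic isomorphism in codimension one. In particular,
\[
\cA(\sd)=\cA(\sd')=\bigcap_{\sd''}\OO(T_{\sd''}),
\]
where the intersection is taken over the charts of all seeds in the mutation class.
\end{theorem}

The first statement implies the second, since the charts $T_h$ belong to the mutation class. It also shows that spaces of sections of all divisor classes are preserved.

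It suffices to treat one mutation. We first follow the walls that do not take part in it, and then the remaining divisors.

\subsection{Transport of walls}

\begin{lemma}\label{lem:transport}
Let $T\dashrightarrow T'$ be regular at the corner, and let $h=(v,m)$ with $m$ general. Then $\nu_h$ is mapped to $\nu_{h'}$, where $h'$ has the same labels and the same divisor in the corner.
\end{lemma}

Let $n_k$ be the labels of $h$, so that $s=\langle v,x\rangle-m$ equals $\sum n_k\varphi_k$ plus a constant. For general $m$, the divisor $s=0$ is not one of the excluded divisors. Near its general point in the corner, choose local coordinates consisting of $s$, the $t_k$, and $g-1$ further functions of $x$. On $T_h$ the coordinates $t_k$ are replaced by $t_k/s^{n_k}$, and $\nu_h$ is the order in $s$. Hence $\nu_h$ is the weighted order of Taylor series, with weight $1$ for $s$, weights $n_k$ for $t_k$, and weight $0$ for the other coordinates. The same description holds for $\nu_{h'}$.

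By \eqref{eq:corner}, the residue of $\omega$ along $t_k=0$ is $d\varphi_k$. It is also $d\varphi'_k$, because the map is symplectic and all $t_j'/t_j$ are units. So $\varphi'_k-\varphi_k$ is constant on $t_k=0$. Therefore $s'-s$ lies in the ideal generated by those $t_k$ with $n_k>0$, and $s'$ has weight at least one. Also $t'_k$ has weight $n_k$. The same holds with the two charts interchanged, so the two weight filtrations coincide. This proves the lemma.

The swap is an isomorphism of charts. The shear at $h$ is an isomorphism away from $\mathbf B_h$ and preserves the pair of divisors over $\mathbf B_h$, by definition. Together with Lemma \ref{lem:transport}, this proves Theorem \ref{thm:laurent} for swaps and shears.

\subsection{Divisors under the join}

By Lemma \ref{lem:transport}, we may omit all walls except $h_0$ and $h_\pm$. The other nodes then form a direct factor, and we omit them too. Let $X_1$ and $X_2$ be the varieties of the split and the merged seed. We show that the join is defined at the general point of every prime divisor of $X_1$, with values in $X_2$.

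Near $c$ we can write
\[
A'=\rho_\alpha A+\vt_c\tilde R,\qquad B'=\rho_\beta B+\vt_c\tilde S,
\]
where $\tilde R$ and $\tilde S$ are local extensions of $R_\alpha$ and $1/R_\beta$, and $\rho_\alpha,\rho_\beta$ do not depend on $\xi$. The number $\rho_\alpha$ equals $A'(c)/A(c)$ when $A(c)\neq0$, and it is regular on the whole chart. For fixed $A$, it is a linear form in $R_\alpha$ whose kernel is the hyperplane of global sections of $\alpha'(-c)$. So $\{\rho_\alpha=0\}$ is a reduced prime divisor, and the same holds for $\rho_\beta$. The join takes the form
\begin{equation}\label{eq:matrix}
\vt_cQ=\det\begin{pmatrix}A&A'\\B'&\rho_\alpha\rho_\beta B\end{pmatrix},
\end{equation}
and $R$ is the ratio of the two rows on $D_Q$.

\subsubsection*{The open set $\rho_\alpha\rho_\beta\ne0$}
Away from $c$ neither row vanishes, because $R_\alpha$ and $R_\beta$ are invertible. Near $c$, subtract $\rho_\alpha$ times the first column from the second and divide the result by $\vt_c$. The new matrix has determinant $Q$, and its rows at $c$ are $(A,\tilde R)$ and $(\rho_\beta B,-\rho_\alpha\tilde S)$. They do not vanish either. Hence the ratio of the rows is invertible on $D_Q$. Moreover $Q\not\equiv0$, since otherwise this ratio would trivialize $M$. So this open set is mapped to the merged chart.

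\subsubsection*{The divisors $\rho_\alpha=0$ and $\rho_\beta=0$}
Put $\varepsilon=\rho_\alpha$ and consider a general point of $\varepsilon=0$. There $Q=-(A'/\vt_c)B'$. Its zeros are general subject to one condition: those $b$ of them that are zeros of $B'$ add up to $[\beta']$. Let $x_j$, $j\in J$, be the nearby zeros of $Q$ for small $\varepsilon$. Then
\[
B'(x_j)=\varepsilon\rho_\beta\,\frac{AB}{A'}(x_j),\qquad j\in J.
\]
So $r_j=A(x_j)/B'(x_j)$ has a simple pole in $\varepsilon$ for $j\in J$, and it is a unit for $j\notin J$. Furthermore,
\[
\sum_{j\in J}x_j-[\beta']=\varepsilon\rho_\beta\sum_{B'(w)=0}\operatorname{Res}_{w}\frac{AB}{A'B'}\,d\xi+O(\varepsilon^2).
\]
The sum of residues is nonzero at a general point. Indeed, $\beta\not\cong\beta'$, so $B$ can take arbitrary values at the zeros of $B'$. By \eqref{eq:F}, all $r_j$ become units after the shear at $h_-$. Thus this divisor is mapped to the divisor $\nu_{h_-}$.

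Interchanging the rows and the columns of \eqref{eq:matrix} shows in the same way that $\rho_\beta=0$ is mapped to $\nu_{h_+}$.

\subsubsection*{The divisor $\nu_{h_0}$}
Let $\varepsilon$ be its local equation at a general point. There $\zeta_1=y_a+\kappa+O(\varepsilon)$. We can scale $A'$ so that $A'(y_a)$ is a unit and $A'(y_j)$ has order exactly one for $j<a$. Similarly, $B'(\zeta_1)$ is a unit and $B'(\zeta_j)$ has order exactly one for $j>1$. By interpolation, modulo $\varepsilon$ and up to nonzero constants,
\[
A'=A\,\frac{\vt(\xi-\zeta_1)}{\vt(\xi-y_a)},\qquad B'=B\,\frac{\vt(\xi-y_a)}{\vt(\xi-\zeta_1)} .
\]
Thus $\rho_\alpha\rho_\beta$ is a unit. The determinant \eqref{eq:matrix} is a multiple of $AB$ modulo $\varepsilon$ and vanishes at $c$, so it is divisible by $\varepsilon$.

At the points $y_j$, $j<a$, and $\zeta_j$, $j>1$, the determinant equals $-A'B'$, which has order exactly one. So the reduction of $Q/\varepsilon$ does not vanish at these points. Outside them, both entries of the first column are nonzero except at $y_a$, and both entries of the second column are nonzero except at $\zeta_1$. Since $\zeta_1\ne y_a$, the ratio of the rows is invertible on the zeros of $Q/\varepsilon$. So this divisor is mapped to the merged chart.

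\subsection{Counting divisors}

The join identifies the nowhere vanishing forms $\omega^g$ on $X_1$ and $X_2$. It is therefore \'etale wherever it is defined, and being birational, it is a local isomorphism there. So every prime divisor of $X_1$ is a prime divisor of $X_2$.

Suppose that $X_2$ has $p$ further prime divisors. A relation between their classes would give a nonconstant invertible function on $X_1$, which is impossible by Lemma \ref{lem:chart}. Hence the ranks of the two class groups differ by $p$. These ranks are $|I|+|H|$, that is, $2+1$ and $1+2$. So $p=0$, which completes the proof of Theorem \ref{thm:laurent}.

\begin{remark}
Any node of degree at least three can be cut after adding walls. Shears at fundamental walls adjust $\deg M$, and then we add $h_\pm$. So, up to codimension two, every very general $X(\sd)$ is an open subset of the variety of a seed whose nodes all have degree two.
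\end{remark}

\section{Chains of line bundles}\label{sec:chains}

Our two main applications reduce to the same configuration of sheaves on $E$. In this section we attach a seed to it and show that its two natural exchanges \eqref{eq:exU}, \eqref{eq:exV} are compositions of mutations.

\subsection{The seed of a chain}

Fix pairwise non-isomorphic line bundles $U_k$ of one degree, and pairwise non-isomorphic line bundles $V_k$ of one degree. A \emph{chain} consists of line bundles $\cW_k$, torsion sheaves $\cF_k$, and exact sequences
\begin{equation}\label{eq:chain}
0\to U_k\to\cW_k\to\cF_{k-1}\to0,\qquad 0\to V_k\to\cW_k\to\cF_k\to0 .
\end{equation}
The map $V_k\to\cW_k$ is a section $Q_k$ of $\Lambda_k=\cW_kV_k^{-1}$. The map $U_{k+1}\to\cW_{k+1}$ has the same divisor. The two surjections onto $\cF_k$ give an isomorphism $R_k:\cW_k\to\cW_{k+1}$ on this divisor. Conversely, the pairs $(Q_k,R_k)$ determine the chain.

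So chains, up to rescaling of the maps, form a chart with nodes
\[
(\Lambda_k,M_k),\qquad M_k=\cW_{k+1}\cW_k^{-1}=U_{k+1}V_k^{-1}.
\]
We make it a seed by adding the bifundamental walls $h_k:x_{k,1}-x_{k+1,1}=0$. If $Q_k$ or $Q_{k+1}$ is kept fixed, then $h_k$ stands for the collection of the corresponding walls at its zeros.

\subsection{Exchanges}

Let $\cG$ be the kernel of the difference map $\cW_k\oplus\cW_{k+1}\to\cF_k$. It is a bundle of rank two. It has subbundles $u':U_{k+1}\to\cG$ and $v:V_k\to\cG$, with quotients $\cW_k$ and $\cW_{k+1}$. The maps $U_k\to\cW_k$ and $V_{k+1}\to\cW_{k+1}$ lift uniquely to maps $u,v'$ into $\cG$, because $U_{k+1}U_k^{-1}$ and $V_kV_{k+1}^{-1}$ have no cohomology. We have
\[
\cF_{k-1}=\cG/(u,u'),\qquad \cF_k=\cG/(v,u'),\qquad \cF_{k+1}=\cG/(v,v').
\]
The \emph{$U$-exchange} interchanges $u$ and $u'$ in this description. The \emph{$V$-exchange} interchanges $v$ and $v'$. Neither changes $\cF_{k\pm1}$.

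\begin{lemma}\label{lem:exchange}
Both exchanges are compositions of mutations. The $U$-exchange consists of the shear at $h_{k-1}$, the swap at the node $k$, and the shear at $h_{k-1}^*$. The $V$-exchange is obtained in the same way from $h_k$.
\end{lemma}

Write $[\cdot,\cdot]$ for the exterior product in $\cG$. Up to constants,
\[
Q_{k-1}=[u,u'],\quad Q_k=[v,u'],\quad Q_{k+1}=[v,v'],\qquad R_k=\frac{[f,v]}{[f,u']}\ \text{ on }D_{Q_k},
\]
where $f$ is any local section of $\cG$ with nonzero denominator.

After the $U$-exchange, $\tilde Q_k=[v,u]$ and $\tilde R_k=[f,v]/[f,u]$. Also $R_{k-1}$ is multiplied by $[f,u]/[f,u']$. Taking $f=u$ in $R_k$, $f=u'$ in $\tilde R_k$, and $f=v$ in the last ratio, we get
\begin{equation}\label{eq:exU}
\tilde Q_k=R_kQ_{k-1}\ \text{ on }D_{Q_k},\qquad \tilde R_k=\frac{Q_k}{Q_{k-1}},\qquad \tilde R_{k-1}=R_{k-1}\frac{\tilde Q_k}{Q_k}.
\end{equation}
For a general chain, $\tilde Q_k$ is a general section and has no common zero with $Q_{k-1}$. Then $\cG/u$ is a line bundle, and the result is again a chain. The shear at $h_{k-1}$ replaces $(R_{k-1},R_k)$ by $(R_{k-1}/Q_k,R_kQ_{k-1})$. So \eqref{eq:exU} is the stated composition, with $e=1$.

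After the $V$-exchange, $\tilde Q_k=[v',u']$, and the same substitutions give
\begin{equation}\label{eq:exV}
\tilde Q_k=\frac{Q_{k+1}}{R_k}\ \text{ on }D_{Q_k},\qquad \tilde R_k=\frac{Q_{k+1}}{Q_k},\qquad \tilde R_{k+1}=R_{k+1}\frac{Q_k}{\tilde Q_k}.
\end{equation}
This is the stated composition with $e=-1$. In both cases the walls adjacent to the node $k$ are already normalized as the swap requires. So the resulting seed is the seed of the new chain, and the lemma is proved.

\section{Monodromy manifolds}\label{sec:mon}

Consider a system $Y(qz)=Y(z)L(z)$, where $L$ is an $n\times n$ polynomial matrix of degree $d$, with $n,d\ge2$. Assume that the lowest and the highest coefficient are invertible, each with eigenvalues distinct modulo $q^\Z$. The Birkhoff connection matrix, stripped of the local exponents, is a matrix of theta functions of degree $d$ \cite{ORS,RS}. We view it as a map
\[
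C:\ \bigoplus_{j=1}^nV_j\longrightarrow\bigoplus_{i=1}^nU_i,\qquad \deg V_j=0,\quad\deg U_i=d .
\]
The exponents determine the line bundles $U_i,V_j$. The zeros of $\det L$ determine $\det C$ up to a constant. Let $f$ be this section, with zeros $z_1,\dots,z_{nd}$, and put
\[
\widetilde{\mathcal M}=\{C:\det C\in\C^*f\}.
\]
The diagonal matrices act on the left and on the right through a torus $\mathbf D$ of dimension $2n-1$. The \emph{monodromy manifold} is $\mathcal M=\operatorname{Spec}\OO(\widetilde{\mathcal M})^{\mathbf D}$.

Let $Q_k$ be the leading $k\times k$ minor of $C$, with $Q_0=1$. Let $S_k$ be the minor obtained from $Q_k$ by replacing row $k$ with row $k+1$. In this section we prove the following

\begin{theorem}\label{thm:mon}
For very general $U_i,V_j,z_l$ we have $\OO(\mathcal M)=\cA(\sd)$. Here $\sd$ has nodes of degrees $d,2d,\dots,(n-1)d$ with twists $U_{k+1}V_k^{-1}$. Consecutive nodes are connected by bifundamental walls, and the last node has fundamental walls at $z_1,\dots,z_{nd}$. The chart is given by
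\begin{equation}\label{eq:GT}
Q_k,\qquad R_k=S_k/Q_{k-1}\ \text{ on }D_{Q_k},\qquad k=1,\dots,n-1 .
\end{equation}
Outside codimension two, $\widetilde{\mathcal M}$ is a principal $\mathbf D$-bundle over $X(\sd)$. Every reordering of the $U_i$, of the $V_j$, and of the $z_l$ is a composition of mutations.
\end{theorem}

\subsection{From matrices to chains}

Put $U^k=U_1\oplus\dots\oplus U_k$ and $V^k=V_1\oplus\dots\oplus V_k$. Let $\mathbf M$ be the space of all $C$ with $\det C\not\equiv0$. Let $Z_k\subset\mathbf M$, $k<n$, be the set where the block $V^k\to U^{k+1}$ drops rank at some point of $E$.

If $C\notin\bigcup Z_k$, then
\[
\cW_{k+1}=\operatorname{coker}(V^k\to U^{k+1}),\qquad \cF_k=\operatorname{coker}(V^k\to U^k)
\]
form a chain with $\cF_0=0$. Indeed, $\cW_{k+1}$ is a line bundle, and the maps to it from $U_{k+1}$ and $V_{k+1}$ are $\pm Q_k$ and $\pm Q_{k+1}$. If $Q_k$ vanished identically, then $U_{k+1}$ would embed into $V^k$, which is impossible by degrees. The maps $U^k\to\cW_k$ and $U^{k+1}\to\cW_{k+1}$ are given by cofactors. On $U_k$ they are $\pm Q_{k-1}$ and $\pm S_k$, which gives \eqref{eq:GT}.

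Conversely, a chain determines $C$. Suppose that we have constructed a surjection $U^k\to\cF_k$ with kernel $V^k$. It lifts uniquely to $\cW_{k+1}$, since $\operatorname{Hom}(U^k,U_{k+1})=\operatorname{Ext}^1(U^k,U_{k+1})=0$. Together with $U_{k+1}\to\cW_{k+1}$, the lift gives a surjection $U^{k+1}\to\cW_{k+1}$ whose kernel projects isomorphically onto $V^k$. The preimage of $V_{k+1}\subset\cW_{k+1}$ is an extension of $V_{k+1}$ by $V^k$. It splits uniquely, for the same reason. This constructs the next block of $C$ and the surjection $U^{k+1}\to\cF_{k+1}$.

The construction works in families. The torus $\mathbf D$ acts by rescaling $Q_1,\dots,Q_n$ and $R_1,\dots,R_{n-1}$, and the $2n-1$ characters involved form a basis of its character lattice. So $\widetilde{\mathcal M}\setminus\bigcup Z_k$ is a principal $\mathbf D$-bundle over the chart $T$ of $\sd$.

For this chain $\cG=\operatorname{coker}(V^{k-1}\to U^{k+1})$. The $U$-exchange and the $V$-exchange are the transpositions of the rows $k,k+1$ and of the columns $k,k+1$. By Lemma \ref{lem:exchange} they are compositions of mutations. Reordering the $z_l$ relabels the walls.

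The seed is very general. Indeed, its walls fix the relative translations of the nodes and of the points $z_l$. Then $\Lambda_k\Lambda_{k-1}^{-1}=U_kV_k^{-1}$ and $M_k=U_{k+1}V_k^{-1}$ recover all $U_i,V_j$ up to a common twist. Modulo this twist and a common translation, the data depend on $2n+nd-3$ parameters, and so does the seed.

\subsection{The remaining divisors}

Let $Z_k^t$, $S_k^t$, $R_k^t$ be defined in the same way from the transposed matrix. Then $\widetilde{\mathcal M}\setminus\bigcup Z^t_k$ is a principal bundle over a second chart. The Desnanot-Jacobi identity gives $S_kS_k^t=-Q_{k-1}Q_{k+1}$ on $D_{Q_k}$. Hence, up to sign,
\[
\frac1{R_k^t}=R_k\,\frac{Q_{k-1}}{Q_{k+1}} .
\]
The right side is the result of shearing at all walls of $\sd$. So the two charts together have exactly the prime divisors of $X(\sd)$.

It remains to show that each $Z_k\cap Z_l^t$ has codimension at least two. Since $d\ge2$, the value of $C$ at any point of $E$ can be an arbitrary matrix. So the pairs $(\xi,C)$ for which the block drops rank at $\xi$ form an irreducible variety of codimension two in $E\times\mathbf M$. Hence $Z_k$ is irreducible and proper, and so is $Z_l^t$.

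These two sets are different. Suppose that $l\le k$. Take a matrix whose entries in row $k+1$ and columns $1,\dots,k$ vanish, and whose other entries are general. Its determinant is not identically zero. It lies in $Z_k$, because the block drops rank at the zeros of $Q_k$. It does not lie in $Z_l^t$, which involves only the first $l$ rows. The case $l>k$ is symmetric. Therefore $Z_k\cap Z^t_l$ has codimension at least two in $\mathbf M$.

The variety $\widetilde{\mathcal M}$ is a general fibre of the map $\det:\mathbf M\to|\Lambda_n|$. It is therefore smooth, and it meets $\bigcup Z_k\cap Z_l^t$ in codimension at least two. Regular functions extend across this set, so the invariant ones are exactly the functions regular on both charts. This completes the proof of Theorem \ref{thm:mon}.

\begin{remark}
For $n=2$ and $d=3$ we get one node of degree three with six fundamental walls. After three shears the twist has degree zero, and the cut with $a=b=2$ applies. It gives two nodes of degree two, connected by a bifundamental wall and carrying two fundamental walls each. So one monodromy manifold can have seeds of different shapes.
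\end{remark}

\section{Elliptic cluster surfaces}\label{sec:surf}

In this section we consider seeds with one node of degree two, a twist of degree two, and $F\le8$ walls. We identify their varieties, recover the transformation of \cite{Gav}, and prove the following

\begin{theorem}\label{thm:surf}
Let $\sd,\sd'$ be such seeds, with $\sd$ very general. Every symplectic map $X(\sd)\dashrightarrow X(\sd')$ that is an isomorphism in codimension one is a composition of mutations. In particular, so are the flows of Sakai's elliptic Painlev\'e equation.
\end{theorem}

\subsection{Blow-ups of a quadric}

Extending $R$ to a section of $M$, we identify the chart with $\PP^1\times\PP^1\setminus\mathcal C$. Here $\mathcal C\cong E$ is the smooth curve of bidegree $(2,2)$ formed by the pairs with a common zero. Every wall is fundamental, and $\nu_h$ is the exceptional divisor over the point $m\in\mathcal C$. So, up to finitely many points, $X(\sd)=\Sigma\setminus\mathcal C$, where $\Sigma$ is the blow-up of $F$ points of $\mathcal C$.

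For $F=4$ this is the case $n=d=2$ of Theorem \ref{thm:mon}. It agrees with the Segre surface of $q$-Painlev\'e VI found in \cite{JR,JMR}. For $F=8$ it is the space of initial conditions of the elliptic Painlev\'e equation, whose flows are symplectic isomorphisms between such surfaces \cite{Sak}.

For $F=0$, use the variables $u=q^\sigma$, $\check u=q^{\check\sigma}$, $S$, $\check S$, $t$ of \cite[Section 7.3]{Gav}. Let $Q$ vanish at $\frac12\log t\pm\log u$, and let $Q'$ vanish at $\pm\log\check u$. The formulas for $S^2$ and $\check S^2$ given there read
\[
t^{-2\sigma}S^{-2}=\frac{Q'(x_1)}{Q'(x_2)},\qquad t^{2\check\sigma}\check S^{-2}=\frac{Q(y_1)}{Q(y_2)} .
\]
Thus the connection map of $q$-Painlev\'e III$_3$ is the swap.

\subsection{Isomorphisms}

Let $H_1,H_2,E_1,\dots,E_F$ be the classes of the two rulings and of the exceptional curves. For $F\le8$, the group of isometries of $\operatorname{Pic}\Sigma$ fixing the canonical class is generated by the reflections in $H_1-H_2$, $H_1-E_1-E_2$ and $E_j-E_{j+1}$, whenever these classes exist \cite{Dol,Sak}.

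Each generator is realized by mutations. The first is the swap, and the last is a relabelling. For the second, shear at two walls and replace $M$ by $M\Lambda$. The new chart keeps the first ruling, and its compactification is obtained by contracting $H_1-E_1$ and $H_1-E_2$ instead of $E_1$ and $E_2$. This is the required reflection.

Now take a map as in the theorem. The curve $\mathcal C$ is not rational, so the birational map $\Sigma\dashrightarrow\Sigma'$ cannot contract it, and the same holds for the inverse map and $\mathcal C'$. No other curve is contracted in either direction. So the map is an isomorphism $\Sigma\to\Sigma'$ taking $\mathcal C$ to $\mathcal C'$. After composing it with mutations, we may assume that it preserves all the classes $H_i,E_j$. It then descends to an isomorphism of the quadrics that preserves both rulings. On $\mathcal C$ it preserves the residue $dx$ of $\omega$, so it is a translation. An isomorphism of the quadrics is determined by its restriction to $\mathcal C$. Hence the map is an isomorphism of seeds, which proves Theorem \ref{thm:surf}.

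\section{Elliptic isomonodromic flows}\label{sec:flows}

Following Krichever \cite{Kri}, we consider difference equations $\Psi(\xi+\eta)=\mathsf A(\xi)\Psi(\xi)$ on $E$. The coefficient is a meromorphic isomorphism
\[
\mathsf A:\cV\dashrightarrow\sigma\cV,\qquad \sigma\cV=\tau_\eta^*\cV\otimes\mathcal N .
\]
Here $\cV$ is a bundle of rank $n\ge2$ and degree zero, $\tau_\eta$ is the translation, and $\mathcal N$ is a fixed line bundle of degree zero. In \cite{Kri}, $\mathcal N$ is trivial.

We assume that $\mathsf A$ has $d\ge2$ poles $p_k$ and $d$ zeros $z_k$, all distinct modulo $\eta\Z$, and is holomorphic and invertible elsewhere. Its local Smith forms are $\operatorname{diag}((\xi-p_k)^{-1},1,\dots,1)$ and $\operatorname{diag}(\xi-z_k,1,\dots,1)$. The isomonodromic flows are the meromorphic gauge transformations that shift these points by multiples of $\eta$, with equal total shifts of zeros and poles.

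Use $\mathsf A$ to identify the meromorphic sections of $\cV$ and $\sigma\cV$. Let $\cV_k$ be the bundle that agrees with $\sigma\cV$ at $z_1,p_1,\dots,z_k,p_k$ and with $\cV$ elsewhere. Extend this sequence by
\[
\cV_{k+d}=\sigma\cV_k,\qquad z_{k+d}=z_k-\eta,\qquad p_{k+d}=p_k-\eta .
\]
We call the system \emph{regular} if all the bundles $\cK_k=\cV_{k-1}\cap\cV_k$, of degree $-1$, are stable. This is an open condition. In this section we prove the following

\begin{theorem}\label{thm:flows}
Regular systems with given singular points and given $\det\cV$, up to isomorphism and constant multiples of $\mathsf A$, form the chart of a seed. It has $d$ nodes of degree $n$, connected in a cycle by bifundamental walls. Every isomonodromic flow is a composition of mutations of this seed. For very general $z_k,p_k,\eta$, the flows are symplectic isomorphisms in codimension one between the varieties $X(\sd)$.
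\end{theorem}

\subsection{Fourier-Mukai transform}

We recall the properties of the Fourier-Mukai transform on $E$ \cite{Pol}. It is an equivalence of derived categories, and it sends the skyscraper $\OO_z$ to a line bundle $P_z$ of degree zero. Up to a shift by one, it identifies stable bundles of rank $n$ and degree $-1$ with line bundles of degree $n$, and semistable bundles of degree zero with torsion sheaves. It turns $\sigma$ into a translation followed by a twist with a line bundle of degree zero.

By construction we have exact sequences
\begin{equation}\label{eq:hecke}
0\to\cK_k\to\cV_{k-1}\to\OO_{p_k}\to0,\qquad 0\to\cK_k\to\cV_k\to\OO_{z_k}\to0 .
\end{equation}
For a regular system, $\cV_k$ is semistable. Indeed, a subsheaf of positive degree would meet $\cK_k$ in a subsheaf of non-negative degree. Let $\cW_k$ and $\cF_k$ be the transforms of $\cK_k$ and $\cV_k$. Then \eqref{eq:hecke} becomes the chain \eqref{eq:chain} with
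\[
U_k=P_{p_k},\qquad V_k=P_{z_k},\qquad \deg\Lambda_k=n .
\]
The isomorphism classes of the $\cW_k$ are determined by $\det\cV$ and the singular points. The pair $(Q_{k+d},R_{k+d})$ is a translate of $(Q_k,R_k)$, so the seed closes into a cycle of $d$ nodes.

Conversely, the inverse transform turns such a periodic chain into sequences \eqref{eq:hecke} with stable $\cK_k$. Their composition $\cV_0\dashrightarrow\cV_d=\sigma\cV_0$ is a regular system. Rescaling the maps of the chain changes $\mathsf A$ only by a constant. This proves the first statement of the theorem.

For general zeros, regular systems are dense among the systems considered in \cite{Kri}, where $\cV$ is a sum of line bundles. Indeed, for general summands, a matrix with given poles and residues $a_kb_k^T$ is determined by these residues if $\mathcal N$ is nontrivial. If $\mathcal N$ is trivial, constant diagonal terms may be added, and the residues satisfy $\sum_k(a_k)_i(b_k)_i=0$ for each $i$. In both cases the family is irreducible, and regular systems form a nonempty open part of it.

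\subsection{Flows}

Replacing $\cV_0$ by $\cV_1$ is a meromorphic gauge transformation. It shifts $z_1$ and $p_1$ by $-\eta$ and keeps the other singular points. On the seed it relabels the nodes cyclically and translates one of them, so it is an isomorphism of seeds. Conjugating it by reorderings of the zeros and of the poles, we obtain the shift of any pair $(z_k,p_l)$. These shifts generate all the flows.

It remains to describe the transpositions of $p_k,p_{k+1}$ and of $z_k,z_{k+1}$, for $1\le k<d$. We have the exact sequence
\[
0\to\cK_k\cap\cK_{k+1}\to\cK_k\oplus\cK_{k+1}\to\cV_k\to0 .
\]
So the transform of $\cK_k\cap\cK_{k+1}$ is the bundle $\cG$ of Section \ref{sec:chains}. The sheaf $\cK_k\cap\cK_{k+1}$ has four distinguished enlargements, at $p_k,p_{k+1},z_k,z_{k+1}$. Their extension classes transform into $u,u',v,v'$. An enlargement at one or two of these points transforms into the quotient of $\cG$ by the corresponding maps.

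Hence the transposition of the poles is the $U$-exchange, and the transposition of the zeros is the $V$-exchange. They are performed at all positions congruent to $k$ modulo $d$, which involve disjoint links of the chain. By Lemma \ref{lem:exchange}, both are compositions of mutations of the cyclic seed.

Finally, the seed has $2d$ parameters modulo translations. Up to finite ambiguity, they are
\[
[M_k]=p_{k+1}-z_k,\qquad [\Lambda_k]-[\Lambda_{k-1}]=p_k-z_k,\qquad k=1,\dots,d .
\]
These are independent functions of $z_k,p_k,\eta$, where $\mathcal N$ is chosen so that $n[\mathcal N]=\sum(z_k-p_k)$. So very general data give a very general seed, and Theorem \ref{thm:laurent} applies. This completes the proof of Theorem \ref{thm:flows}.

\section{Discussion}\label{sec:disc}

We close with the questions that our arguments do not answer.

\subsection{Completeness of mutations}
Theorem \ref{thm:surf} describes all symplectic isomorphisms of surfaces. We do not know which isomorphisms in higher dimension are compositions of mutations. The dualities of \cite{Bha} include simultaneous removal of several edges and other Dynkin types, which suggests that further mutations may be needed.

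\subsection{Special parameters and other linear systems}
Theorem \ref{thm:laurent} requires very general parameters. For trivial $\mathcal N$, the flows of Section \ref{sec:flows} are still compositions of mutations, but the parameters satisfy one relation, and we have not checked the Laurent phenomenon there. We have also not treated irregular $q$-difference systems of higher rank, or elliptic Lax pairs other than those of \cite{Kri}.

\subsection{Tau functions and quantization}
In \cite{Gav}, the connection constant of the tau function is obtained from the $q$-derivative of the generating function of the swap. It is natural to ask whether the generating functions of Theorem \ref{thm:gen} give connection constants in the same way for all seeds. Replacing $\gamma$ by the logarithm of the elliptic gamma function should quantize the mutations. The quantum Laurent phenomenon remains open.

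\begin{thebibliography}{GKLO}

\bibitem[BFZ]{BFZ} A. Berenstein, S. Fomin, A. Zelevinsky, \emph{Cluster algebras III: Upper bounds and double Bruhat cells}, Duke Math. J. 126 (2005).

\bibitem[BGM]{BGM} M. Bershtein, P. Gavrylenko, A. Marshakov, \emph{Cluster integrable systems, $q$-Painlev\'e equations and their quantization}, JHEP (2018).

\bibitem[Bha]{Bha} L. Bhardwaj, \emph{Dualities of 5d gauge theories from S-duality}, arXiv:1909.05250.

\bibitem[Dol]{Dol} I. Dolgachev, \emph{Classical Algebraic Geometry: A Modern View}, Cambridge University Press, 2012.

\bibitem[Dzh]{Dzh} A. Dzhamay, \emph{On the Lagrangian structure of the discrete isospectral and isomonodromic transformations}, Int. Math. Res. Not. (2008).

\bibitem[FG]{FG} V. Fock, A. Goncharov, \emph{Cluster ensembles, quantization and the dilogarithm}, arXiv:math/0311245.

\bibitem[FMP]{FMP} M. Finkelberg, M. Matviichuk, A. Polishchuk, \emph{Elliptic zastava}, arXiv:2011.11220.

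\bibitem[FZ]{FZ} S. Fomin, A. Zelevinsky, \emph{Cluster algebras I: Foundations}, J. Amer. Math. Soc. 15 (2002).

\bibitem[Gav]{Gav} P. Gavrylenko, \emph{Riemann-Hilbert problems, Fredholm determinants, explicit combinatorial expansions, and connection formulas for the general $q$-Painlev\'e III$_3$ tau functions}, arXiv:2501.01419.

\bibitem[GHK]{GHK} M. Gross, P. Hacking, S. Keel, \emph{Birational geometry of cluster algebras}, Algebraic Geometry 2 (2015).

\bibitem[GK]{GK} D. Gaiotto, H.-C. Kim, \emph{Duality walls and defects in 5d $\mathcal N=1$ theories}, JHEP (2017).

\bibitem[GKLO]{GKLO} A. Gerasimov, S. Kharchev, D. Lebedev, S. Oblezin, \emph{On a class of representations of the Yangian and moduli space of monopoles}, Comm. Math. Phys. 260 (2005).

\bibitem[HP]{HP} Z. Hua, A. Polishchuk, \emph{Shifted Poisson geometry and meromorphic matrix algebras over an elliptic curve}, arXiv:1712.01659.

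\bibitem[JMR]{JMR} N. Joshi, M. Mazzocco, P. Roffelsen, \emph{Segre surfaces and geometry of the Painlev\'e equations}, preprint (2024).

\bibitem[JR]{JR} N. Joshi, P. Roffelsen, \emph{On the monodromy manifold of $q$-Painlev\'e VI and its Riemann-Hilbert problem}, arXiv:2202.10597.

\bibitem[Kri]{Kri} I. Krichever, \emph{Analytic theory of difference equations with rational and elliptic coefficients and the Riemann-Hilbert problem}, arXiv:math-ph/0407018.

\bibitem[NRK]{NRK} F. Nijhoff, O. Ragnisco, V. Kuznetsov, \emph{Integrable time-discretisation of the Ruijsenaars-Schneider model}, Comm. Math. Phys. 176 (1996).

\bibitem[NTY]{NTY} M. Noumi, S. Tsujimoto, Y. Yamada, \emph{Pad\'e interpolation for elliptic Painlev\'e equation}, arXiv:1204.0294.

\bibitem[ORS]{ORS} Y. Ohyama, J.-P. Ramis, J. Sauloy, \emph{The space of monodromy data for the Jimbo-Sakai family of $q$-difference equations}, arXiv:2005.10122.

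\bibitem[Pol]{Pol} A. Polishchuk, \emph{Abelian Varieties, Theta Functions and the Fourier Transform}, Cambridge University Press, 2003.

\bibitem[Rai]{Rai} E. Rains, \emph{The birational geometry of noncommutative surfaces}, arXiv:1907.11301.

\bibitem[RS]{RS} J.-P. Ramis, J. Sauloy, \emph{Geometry of the space of monodromy data}, arXiv:2301.04083.

\bibitem[Sak]{Sak} H. Sakai, \emph{Rational surfaces associated with affine root systems and geometry of the Painlev\'e equations}, Comm. Math. Phys. 220 (2001).

\bibitem[SW]{SW} V. Spiridonov, S. O. Warnaar, \emph{Inversions of integral operators and elliptic beta integrals on root systems}, Adv. Math. 207 (2006).

\bibitem[Tel]{Tel} C. Teleman, \emph{The r\^ole of Coulomb branches in 2D gauge theory}, J. Eur. Math. Soc. 23 (2021).

\end{thebibliography}

\end{document}
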